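# Homological mirror symmetry for hypersurface cusp singularities in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Keating proved homological mirror symmetry for the Milnor fibres of the surface singularities $x^p+y^q+z^r+axyz$. We prove it for $x_1^{p_1}+\dots+x_n^{p_n}+a\,x_1\cdots x_n$ with $\sum 1/p_j\le 1$, for every $n\ge3$. The wrapped Fukaya category is the derived category of an explicit smooth Calabi–Yau orbifold. More generally, we find the mirror of every singularity in at least three variables obtained by adding one monomial of lower weight to a Brieskorn–Pham polynomial. We also prove the remaining Brieskorn–Pham cases of the $\mathbb Z$-graded Lekili–Ueda conjecture in these dimensions.

## 1. Introduction

Write $M_f$ for the Milnor fibre of $f$ at the origin, as a Liouville domain. Write $\mathcal W$ for the split-closed pretriangulated wrapped Fukaya category, $\mathbb Z$-graded and over $\mathbb C$.

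### Known results

For $f=x^p+y^q+z^r+axyz$ with $1/p+1/q+1/r\le1$, Keating [K1] proved
$$\mathcal W(M_f)\simeq D^b\mathrm{Coh}(Y_{p,q,r}\setminus D),\tag{1}$$
where $Y_{p,q,r}$ is a rational surface and $D$ is an anticanonical cycle. Hacking and Keating [HK] extended this to all log Calabi–Yau surfaces with maximal boundary and distinguished complex structure. The recent developments [Si, Va, Le] are also in complex dimension two.

For Milnor fibres of arbitrary dimension, the known mirror theorems concern weighted homogeneous singularities. Lekili and Ueda conjectured a mirror for the Milnor fibre of any invertible polynomial [LU1], and proved the conjecture for simple singularities [LU2]. For Brieskorn–Pham polynomials $\sum x_j^{p_j}$:

- Gammage [Ga] proved a $\mathbb Z/2$-graded version.
- Li [Li2] proved a version for double suspensions.
- Lekili and Ueda [LU3] proved the $\mathbb Z$-graded conjecture when $\sum1/p_j\neq1$. Their proof is written for $p_j\geq3$.

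Beyond the weighted homogeneous case, Li [Li1] described the wrapped Fukaya categories of once-stabilised surface cusps as Calabi–Yau completions of quiver algebras.

### New results

Throughout, $n\ge3$ and $p=(p_1,\dots,p_n)$ with all $p_j\ge2$. Put
$$w_p=\sum_{j=1}^n x_j^{p_j},\qquad V_p=w_p^{-1}(1),\qquad W_p=\sum_{j=1}^n z_j^{p_j}-z_0z_1\cdots z_n .$$
Grade $\mathbb C[z_0,\dots,z_n]$ by the abelian group
$$L_p=\langle \vec z_1,\dots,\vec z_n,\vec w\mid p_j\vec z_j=\vec w\rangle,\qquad \vec z_0=\vec w-\vec z_1-\dots-\vec z_n .$$
Let $\Gamma_p=\mathrm{Hom}(L_p,\mathbb C^*)$ and
$$U_p=\big[\{W_p=0,\ (z_1,\dots,z_n)\ne0\}/\Gamma_p\big].$$
The critical locus of $W_p$ is the $z_0$-axis, and $\sum_{j\geq0}\vec z_j=\vec w$. So $U_p$ is a smooth Deligne–Mumford stack of dimension $n-1$ with trivial canonical bundle.

**Theorem A.** *Let $f=w_p+a\,x_1\cdots x_n$. Suppose either that $\sum1/p_j<1$ and $a\ne0$, or that $\sum1/p_j=1$ and $f$ has an isolated singularity. Then*
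$$\mathcal W(M_f)\simeq D^b\mathrm{Coh}(U_p).$$

For $n=3$ this is (1), by the McKay correspondence (§7). The cusps belong to a larger class. Let $m\in\mathbb Z_{\ge0}^n$ satisfy
$$\sum m_j\ge2,\qquad \sigma:=\sum m_j/p_j<1,\tag{2}$$
and let $I=\{j:m_j>0\}$. On $\mathbb A^{n+2}$, with coordinates $z_0,\dots,z_n,v$, put
$$W_{p,m}=\sum_{j=1}^n v^{m_j}z_j^{p_j}-v\,z_0z_1\cdots z_n,\qquad Y_m=\{z_j\neq0\text{ for some }j\in I\}.$$
The grading group is
$$L_{p,m}=\langle \vec z_1,\dots,\vec z_n,\vec v,\vec w\mid p_j\vec z_j+m_j\vec v=\vec w\rangle,\qquad \vec z_0=\vec w-\vec v-\vec z_1-\dots-\vec z_n .$$
We write $\mathrm{mf}$ for categories of graded matrix factorizations (§2).

**Theorem B.** *Let $f=w_p+a\,x^m$, with $a\neq0$ and $m$ as in (2). Then*
$$\mathcal W(M_f)\simeq \mathrm{mf}(Y_m,W_{p,m}).$$

For example, $m=(1,1,1,0,\dots,0)$ covers the stabilisations of Keating's cusps by any number of squares.

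**Theorem C.** *For every $p$, we have $\mathcal W(V_p)\simeq\mathrm{mf}(\mathbb A^{n+1},W_p)$.*

To my knowledge, Theorem A is new for every $n\geq4$, and Theorem B is new outside the cases listed above. Theorem C is the Lekili–Ueda conjecture for Brieskorn–Pham polynomials. Its new content is the $\mathbb Z$-graded statement in the Calabi–Yau case $\sum1/p_j=1$, $n\geq4$, and a proof that allows any number of exponents to equal $2$. For instance, $\{x_1^n+\dots+x_n^n=1\}$ is mirror to a finite quotient of the total space of the Dwork pencil over $\mathbb A^1$.

The other two equivalences in [K1] concern an auxiliary Lefschetz fibration on $M_f$ and its fibre. I do not generalise those.

### Method

The Milnor fibre of $w_p+ax^m$ is a Weinstein subdomain of $V_p$, as for any adjacency of singularities [K2]. The main work is to determine the cocores of the complementary cobordism and their mirror images. A convexity argument does this. The same argument passes from exponent $2p_n$ to exponent $p_n$, so we need [LU3] only for large exponents.

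Several ideas come from elsewhere. Viterbo restriction appears as the mirror of restriction to an open set in [GS, KW, HS]. Degenerations along circuits are related to birational changes of the mirror in [DKK]. Our positive real critical point is analogous to Galkin's conifold point [Gal].

## 2. Conventions and quoted results

All quotient categories are split-closed, and $\langle\,\cdot\,\rangle$ denotes the thick subcategory generated. We write $E\sim E'$ for isomorphism up to shift. Hypersurfaces in $\mathbb C^n$ are graded by their residue volume forms. Our Lagrangians are discs or simply connected spheres, so each defines an object up to shift.

Let $W$ be homogeneous of degree $\vec w$ in a polynomial ring $Q$ graded by a finitely generated abelian group $L$. Let $Y\subset\operatorname{Spec}Q$ be an invariant open set. Then $\mathrm{mf}(Y,W)$ is the $L$-graded singularity category $D^b\mathrm{Coh}/\mathrm{Perf}$ of $Y\cap W^{-1}(0)$, or equivalently the derived category of $L$-graded factorizations. We use three standard facts.

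- The twist $(\vec w)$ equals the shift $[2]$.
- The partial derivatives of $W$ act as zero on every object.
- Suppose $W$ lies in the ideal of a homogeneous regular sequence $a_1,\dots,a_r$. Then $Q/(a_1,\dots,a_r)$ is represented by a Koszul factorization. Up to multiples of $\vec w$, its free summands are $Q(-\sum_{j\in J}\deg a_j)$ for $J\subset\{1,\dots,r\}$.

Put $\Lambda_p=\prod\mathbb Z/p_j=L_p/\vec w$. It acts on $V_p$ by $g_k=\mathrm{diag}(e^{2\pi i k_j/p_j})$. In $\mathrm{mf}(\mathbb A^{n+1},W_p)$ consider
$$K=\mathbb C[z_0,\dots,z_n]/(z_1,\dots,z_n),\qquad O=K/z_0K .$$
For $k\in\Lambda_p$, the twists $K(k)$ and $O(k)$ are defined up to shift.

We quote the following results.

**(F1) Continuation** [CE, GPS1]. A path of Liouville domains induces an equivalence of wrapped Fukaya categories. Its action on isomorphism classes depends only on the homotopy class of the path. It identifies, up to shift, the members of a smooth family of Lagrangian spheres, or of Lagrangian discs that are cylindrical at infinity.

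**(F2) Viterbo restriction** [GPS2, Proposition 11.2 and its proof]. Let $X'\subset X$ be Liouville domains, with $X'$ and the cobordism $X\setminus X'$ Weinstein. Then $\mathcal W(X')$ is the quotient of $\mathcal W(X)$ by the Lagrangian cocores of the cobordism. The cocore in $X$ of a critical point in $X'$ maps to its cocore in $X'$.

**(F3) Windows** ([Se], [HL], [BFK, §3]). Let $\omega:L\to\mathbb Q$ be a homomorphism with $\omega(\vec w)=0$. Suppose the positive $\omega$-weights of the coordinates sum to $1$ and the negative ones sum to $-1$. Let $Y_+$ (respectively $Y_-$) be the set where some coordinate of positive (respectively negative) weight is nonzero. For each $\tau\in\mathbb R$ there is a full subcategory $\mathcal G_\tau\subset\mathrm{mf}(\operatorname{Spec}Q,W)$ such that both restrictions $\mathcal G_\tau\to\mathrm{mf}(Y_\pm,W)$ are equivalences. It contains every matrix factorization whose summands $Q(\ell)$ all satisfy $\tau\le\omega(\ell)<\tau+1$.

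**(F4) Derived Knörrer periodicity** (Isik, Shipman; equivariant form in [Hi]). Let a reductive group $\Gamma$ act on a smooth quasi-affine variety $N$, and let $W$ be a nonzero semi-invariant function. Then $D^b\mathrm{Coh}[W^{-1}(0)/\Gamma]$ is equivalent to the category of $\Gamma\times\mathbb C^*$-equivariant factorizations of $vW$ on $N\times\mathbb A^1_v$. Here $\Gamma$ preserves $vW$, and $\mathbb C^*$ scales $v$ with weight one.

**(F5)** [FU]. The $L_p$-graded category $\mathrm{mf}(\mathbb A^n,\sum z_j^{p_j})$ is generated by the twists $\mathbb C(k)$ of the residue field with $0\le k_j\le p_j-2$.

The last result involves the standard vanishing cycles. For small $\delta>0$, put $P_j(x)=x^{p_j}+\delta e^{-\pi i/p_j}x$ and
$$\gamma_j=\{re^{i(\vartheta+\pi/p_j)}:\ r^{p_j-1}=\delta\sin\vartheta/\sin p_j\vartheta,\ |\vartheta|<\pi/p_j\}.$$
On the curve $\gamma_j$, the function $P_j$ is real and proper, and its only critical point is a nondegenerate minimum. So $\prod\gamma_j$ is a Lefschetz thimble of $\sum P_j(x_j)$. It meets the fibre over $1$ in a sphere, which is Lagrangian for every product Kähler form. Continue this sphere to $V_p$, call it $S_0$, and put $S_k=g_kS_0$. Projecting to $x_n$ shows that these are the iterated matching spheres of [FU, LU3].

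**(F6)** [LU3, Theorem 4.1 and its proof]. If all $p_j\ge n+2$, there are a sign $\varsigma=\pm1$ and an equivalence $\Phi:\mathcal W(V_p)\to\mathrm{mf}(\mathbb A^{n+1},W_p)$ with $\Phi(S_k)\sim O(\varsigma k)$ for all $k\in\Lambda_p$.

The statement about objects is how the equivalence in [LU3] is constructed. Their Proposition 4.2 matches the lifts of the Seidel–Sheridan sphere, indexed by $\Lambda_p$, with the twists of $O$. The proof of their Proposition 4.3 identifies those lifts with the $S_k$. Koszul duality then extends the equivalence to $\mathcal W(V_p)$. The sign depends on conventions and will not matter.

## 3. Matrix factorizations

**Lemma 3.1.** *Suppose all $p_j\ge n+2$. Let $E\in\mathrm{mf}(\mathbb A^{n+1},W_p)$ and $l\in\Lambda_p$. Suppose $\dim\mathrm{Hom}^*(E,O(k))$ is $1$ for $k\in l-\{0,1\}^n$ and $0$ otherwise. Then $E\sim K(l)$.*

*Proof.* After twisting, assume $l=0$. Give $\vec w$ rational degree $1$. Then
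$$\deg z_0=1-\sum_{j=1}^n 1/p_j>\max_{j\ge1}\deg z_j,$$
and all the variables have positive degree. The category of graded factorizations is therefore Krull–Schmidt. Every object has a *reduced* representative, meaning one whose differential $d$ vanishes at the origin. Homotopy equivalent reduced factorizations are isomorphic. Take $E$ reduced.

A bar denotes reduction modulo $z_0$. Thus $\bar K$ is the residue field, and $\mathrm{Hom}^*(\bar E,\bar K(k))=\mathrm{Hom}^*(E,O(k))$. The Koszul factorization shows that $\mathrm{Hom}^*(\bar K,\bar K(k))$ has the same dimensions.

Among the $k$ in (F5), only $k=0$ lies in $-\{0,1\}^n$. After shifting $E$, choose a nonzero map $\bar E\to\bar K$. It induces an isomorphism on morphisms to each generator in (F5), so it is an isomorphism.

Hence $E=\mathbb C[z_0,\dots,z_n]\otimes\bigwedge(\theta_1,\dots,\theta_n)$, with $d$ equal to the Koszul differential modulo $z_0$. For $|J|=2r+1$, the coefficient of $1$ in $d\theta_J$ has degree $\sum_{j\in J}1/p_j-r$. This is less than $\deg z_0$, so the coefficient does not involve $z_0$. It is therefore $z_j$ if $J=\{j\}$, and zero otherwise.

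Taking the coefficient of $1$ modulo $(z_1,\dots,z_n)$ thus defines a morphism $E\to K$. Its cone is zero modulo $z_0$. The reduced representative of the cone then has rank zero, so the morphism is an isomorphism. ∎

For $m$ as in (2), define $\nu:\Lambda_p\to\mathbb R/\mathbb Z$ by $\nu(k)=\sum m_jk_j/p_j$. A *band* is a set $\nu^{-1}(\mathcal J)$, where $\mathcal J$ is an open arc of length $1-\sigma$ whose endpoints are not values of $\nu$. If $B$ is a band, so is $-B$.

**Proposition 3.2.** *For every band $B$,*
$$\mathrm{mf}(\mathbb A^{n+1},W_p)/\langle K(k):k\in B\rangle\simeq\mathrm{mf}(Y_m,W_{p,m}).$$

*Proof.* Let $Q=\mathbb C[z_0,\dots,z_n,v]$. Define $\omega:L_{p,m}\to\mathbb Q$ by
$$\omega(\vec w)=0,\qquad\omega(\vec v)=-1,\qquad\omega(\vec z_j)=m_j/p_j\quad(j\geq1).$$
Then $\omega(\vec z_0)=1-\sigma$. So (F3) applies, with $Y_-=\{v\ne0\}$ and $Y_+=Y_m\cup\{z_0\neq0\}$. Since $\vec v$ has infinite order and $L_{p,m}/\vec v=L_p$, setting $v=1$ identifies $\mathrm{mf}(Y_-,W_{p,m})$ with $\mathrm{mf}(\mathbb A^{n+1},W_p)$.

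Write the arc defining $B$ as $(\tau+\sigma,\tau+1)$ modulo $1$. Put
$$\widetilde K=Q/(z_1,\dots,z_n),\qquad \widetilde B=\{\ell\in L_{p,m}:\tau+\sigma\le\omega(\ell)<\tau+1\}.$$
The Koszul factorization of $\widetilde K$ has weights in $[-\sigma,0]$. Hence $\widetilde K(\ell)\in\mathcal G_\tau$ for $\ell\in\widetilde B$.

We have $\omega\equiv\nu$ modulo $1$ and $\omega(\vec v)=-1$. So on $Y_-$ these objects restrict, up to shift, to exactly the $K(k)$ with $k\in B$.

On $Y_+$, the function $z_0$ is invertible along the support of $\widetilde K$. Thus $\widetilde K(\ell+\vec z_0)\cong\widetilde K(\ell)$ there. Since $\omega(\vec z_0)=1-\sigma$, the set $\widetilde B$ meets every coset of $\mathbb Z\vec z_0$. The quotient in the statement is therefore
$$\mathrm{mf}(Y_+,W_{p,m})/\langle\widetilde K(\ell):\ell\in L_{p,m}\rangle .\tag{3}$$

The derived category of an open substack is the quotient by the sheaves supported on its complement. On our quasi-affine hypersurfaces, the perfect complexes are split-generated by the twists of the structure sheaf. Hence $\mathrm{mf}(Y_m,W_{p,m})$ is the quotient of $\mathrm{mf}(Y_+,W_{p,m})$ by the finitely generated graded $Q/(W_{p,m})$-modules $N$ killed by all $z_j$ with $j\in I$.

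These modules include the $\widetilde K(\ell)$. It remains to show that each such $N$ lies in the thick subcategory they generate.

For $j\in\{1,\dots,n\}\setminus I$, the derivative $\partial W_{p,m}/\partial z_j$ acts on $N$ as $p_jz_j^{p_j-1}$. It is zero in $\mathrm{mf}$. So $N$ is a summand, in $\mathrm{mf}$, of its Koszul complex on these elements. The cohomology of that complex is supported on $\{z_1=\dots=z_n=0\}$, and so is filtered by finitely generated graded modules over $\widetilde K=\mathbb C[z_0,v]$. This ring is regular, so those modules lie in $\langle\widetilde K(\ell)\rangle$. Thus (3) is $\mathrm{mf}(Y_m,W_{p,m})$. ∎

**Corollary 3.3.** *Let $q=(p_1,\dots,p_{n-1},2p_n)$. There is an equivalence*
$$\mathrm{mf}(\mathbb A^{n+1},W_q)/\langle K(l):l_n\text{ odd}\rangle\simeq\mathrm{mf}(\mathbb A^{n+1},W_p)$$
*taking $K(k_1,\dots,k_{n-1},2k_n)$ to a shift of $K(k)$ for every $k\in\Lambda_p$.*

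*Proof.* Apply the preceding proof to the exponents $q$, with $m=(0,\dots,0,p_n)$ and $\tau=-1/4$. Then $\sigma=1/2$, the band is $\{l_n\text{ odd}\}$, and $Y_m=\{z_n\ne0\}$. Setting $z_n=1$ turns $(L_{q,m},W_{q,m})$ into $(L_p,W_p)$, with $v$ as the last variable.

The Koszul factorization of $K'=Q/(z_1,\dots,z_{n-1},vz_n)$ has weights $0$ and $1/2$. The element
$$\ell=\sum_{j<n}k_j\vec z_j+k_n(2\vec z_n+\vec v)$$
has weight $0$, so $K'(\ell)\in\mathcal G_{-1/4}$. This object restricts to $K(k_1,\dots,k_{n-1},2k_n)$ at $v=1$, and to $K(k)$ at $z_n=1$. ∎

## 4. Morse theory

We use the exhausting strictly plurisubharmonic function
$$\phi(x)=\sum_j\log(1+|x_j|^2/\eta).$$
Each of our arguments involves finitely many families of hypersurfaces, and we take $\eta>0$ small enough for all of them. Each hypersurface carries the Liouville structure induced by $\phi$. We write $|x|=(|x_1|,\dots,|x_n|)$ and $y_j=x_j^{p_j}$.

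A smooth point $x$ of $X=F^{-1}(\epsilon)$ is critical for $\phi|_X$ exactly when $\partial\phi=\lambda\,dF$ at $x$ for some *multiplier* $\lambda\in\mathbb C$. In that case
$$\mu_j=\lambda\,x_j\,\partial_jF,\qquad\text{where }\ \mu_j=\frac{|x_j|^2}{\eta+|x_j|^2}\in[0,1).\tag{4}$$
The Hessian $H$ of $\phi|_X$ is the restriction of the Hessian of $\phi-2\operatorname{Re}(\lambda F)$. Strict plurisubharmonicity gives $H(\xi)+H(i\xi)>0$ for $\xi\neq0$.

Call a critical point *subcritical* if $H$ is positive definite on a real subspace of dimension $n$. Such a point may be degenerate. The condition is open, so a small perturbation of $\phi$ near these points produces only Morse points of index at most $n-2$. They contribute no cocores in (F2), and we make this perturbation without further comment.

The *cocore* of a nondegenerate critical point of index $n-1$ is its unstable manifold for the Liouville flow. It is Lagrangian. If all its nonconstant flow lines reach the boundary, it is a properly embedded disc, and it persists under small deformations.

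**Lemma 4.1.** *In (a) and (b), let $F$ be a real polynomial whose restriction to $\mathbb R^n_{\ge0}$ is a convex function of $(y_1,\dots,y_n)$. Let $e\in\mathbb R$ and $\Omega=\{x\in\mathbb R^n_{\ge0}:F(x)\le e\}$.*

*(a) Let $c\in\mathbb R^n_{>0}$ be a critical point of $\phi|_{F^{-1}(e)}$ with $\lambda>0$. Then $c$ is the unique maximum point of $\phi$ on $\Omega$. It is nondegenerate of index $n-1$, and its cocore is transverse at $c$ to the real locus.*

*(b) Suppose $\Omega\subset[0,T]^n$, and $F<e$ at some point of $[T^{-1},T]^n$. If $\eta$ is small in terms of $T$ and $n$, then such a point $c$ exists.*

*(c) Let $F=P(x_j)+F'$, where $F'$ does not involve $x_j$ and $P(x_j)=bx_j^2+O(x_j^3)$ with $|b|\le1$. Then a critical point with $x_j=0$ and $2|\lambda|\eta<1$ is subcritical.*

*Proof.* (a) On the orthant, $\phi=\sum\log(1+y_j^{2/p_j}/\eta)$. Since $2/p_j\le1$, its Hessian in $y$ is negative definite on the open orthant. The same holds for $\phi-2\lambda F$, so $c$ is the unique maximum point of that function on the closed orthant. For $x\in\Omega\setminus\{c\}$ we get
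$$\phi(x)<\phi(c)+2\lambda(F(x)-e)\le\phi(c).$$
Also, $H$ is negative definite on the tangent space of the real locus, and hence positive definite on $i$ times that space. The remaining claims follow.

(b) On $\Omega\cap\{x_1\cdots x_n=0\}$ we have $\phi\le(n-1)\log(1+T^2/\eta)$. At the given point we have $\phi\ge n\log(1+T^{-2}/\eta)$. So for small $\eta$, the maximum of $\phi$ on $\Omega$ lies in the open orthant. It lies on $F=e$, because $\phi$ increases in each variable. Convexity and the existence of a point with $F<e$ give $dF\ne0$ there. The Lagrange multiplier is positive.

(c) The tangent space splits $H$-orthogonally into the $x_j$-line and a complex subspace of dimension $n-2$. On the $x_j$-line, the quadratic part of $\phi-2\operatorname{Re}(\lambda F)$ is $|x_j|^2/\eta-2\operatorname{Re}(\lambda bx_j^2)$, which is positive definite. Strict plurisubharmonicity gives at least $n-2$ positive directions in the other summand. ∎

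Fix $m$ as in (2). For $0\le t\le1$ and $|\epsilon|\le1$, put
$$f_t=w_p-tx^m,\qquad X_{t,\epsilon}=f_t^{-1}(\epsilon),\qquad\Omega_{t,e}=\{x\in\mathbb R^n_{\ge0}:f_t(x)\le e\},\qquad u=tx^m.$$
Statements about $t=0$ do not involve $m$ and hold for every $p$.

On the orthant, $x^m=\prod y_j^{m_j/p_j}$ is concave in $y$, because $\sigma<1$. So $f_t$ is convex in $y$. Also $x^m\le w_p^\sigma$, so $\Omega_{1,1}$ is compact.

Define a finite group, a character of it, and a constant by
$$G=\{h\in(S^1)^n:h_j^{p_j}=h^m\text{ for all }j\},\qquad\chi(h)=h^m,\qquad \beta^{1-\sigma}=\prod_{j\in I}(m_j/p_j)^{m_j/p_j}.$$
Then $0<\beta<1$. Each $h\in G$ preserves $\phi$ and maps $X_{t,\epsilon}$ to $X_{t,\chi(h)\epsilon}$.

A critical point of $f_t$ satisfies $p_jy_j=m_ju$ for all $j$. If $u=0$, it is the origin. Otherwise $|u|=\beta t^{1/(1-\sigma)}$, and the critical value is $-(1-\sigma)u$. In particular, $X_{t,\epsilon}$ is smooth whenever $|\epsilon|=1$. For $t=1$, the nonzero critical points are the $hx_*$ with $h\in G$, and their critical values are $\chi(h)e_*$, where
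$$x_*=\big((m_j\beta/p_j)^{1/p_j}\big)_j,\qquad e_*=-(1-\sigma)\beta\in(-1,0).$$

Let $\mathcal P=\{(t,1):0\le t\le1\}\cup\{(1,e):0\le e\le1\}$.

**Lemma 4.2.** *For small $\eta$, the following hold.*

*(a) If $x$ is a singular point of $X_{t,\epsilon}$, or a critical point of $\phi$ on it, then $|x|\in\Omega_{t,|\epsilon|}$.*

*(b) For $(t,e)\in\mathcal P$, the point $c(t,e)\in X_{t,e}$ of Lemma 4.1 exists. Its cocore is a properly embedded disc in the smooth locus. These discs form a piecewise smooth family along $\mathcal P$.*

*(c) The critical points of $\phi$ on $V_p=X_{0,1}$ are the points $g_kc(0,1)$, $k\in\Lambda_p$, and subcritical points at lower levels.*

*(d) The critical points of $\phi$ on $X_{1,0}\setminus\{0\}$ are the points $hc(1,0)$, $h\in G$, and subcritical points at lower levels. All satisfy $|x^m|\ge\beta$.*

*Proof.* A smooth point of a fibre is nonzero. So at a critical point of $\phi$, the number $A=\sum\mu_j/p_j$ lies in $(0,n/2)$, and $\lambda\ne0$. Equation (4) and its weighted sum give
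$$\lambda p_jy_j=\mu_j+m_j\lambda u,\qquad A=\lambda\big(\epsilon+(1-\sigma)u\big).\tag{5}$$

(a) Applying the triangle inequality to both equations in (5) gives
$$|\lambda|\,f_t(|x|)=\sum_j|\lambda y_j|-|\lambda u|\le A-(1-\sigma)|\lambda u|\le|\lambda|\,|\epsilon| .$$
At a singular point, $f_t(|x|)=-(1-\sigma)|u|\le0$.

(b) Lemma 4.1(b) applies uniformly along $\mathcal P$. Use the point $(1/n,\dots,1/n)$ when $e=1$, and a fixed positive point near $x_*$ when $t=1$. By (a), there are no singular or critical points above the level of $c(t,e)$. So its cocore is properly embedded. Nondegeneracy and uniqueness give smooth dependence on the parameters.

(c) Here (5) gives $\lambda=A\in(0,n/2)$ and $y_j\ge0$. So $x=g_k|x|$ for some $k$. If no coordinate vanishes, Lemma 4.1(a) gives $|x|=c(0,1)$. Otherwise Lemma 4.1(c) applies, and the level is lower by uniqueness of the maximum.

(d) Here $\lambda u=A/(1-\sigma)>0$. Thus $y_j/u$ is real and at least $m_j/p_j$. It follows that $x=h|x|$ for some $h\in G$. It also follows that
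$$|u|=\prod_{j\in I}|y_j|^{m_j/p_j}\ge\beta^{1-\sigma}|u|^\sigma .$$
Hence $|u|\ge\beta$, and $|\lambda|\le n/(2(1-\sigma)\beta)$ independently of $\eta$. If no coordinate vanishes, then $|x|=c(1,0)$. If $x_j=0$, then $m_j=0$ because $u\neq0$. Lemma 4.1(c) applies, and the level is lower as in (c). ∎

Fix $R>\max_{\Omega_{1,1}}\phi$. By (a), truncating at $\phi=R$ makes the smooth fibres a family of Liouville domains. We keep the same notation for them. For small $r>0$, and then small $\epsilon\ne0$, the subdomain $X_{1,\epsilon}\cap\{\phi\le r\}$ is the Milnor fibre $M_{f_1}$.

These are the usual Liouville structures up to homotopy. Indeed, (a) and the bound $|x^m|\ge\beta$ use only that the $\mu_j$ are nonnegative and not all zero. So they hold throughout the linear interpolation from $\phi$ to $\sum|x_j|^2$.

**Definition.** Let $C_k\subset V_p$ be the cocore of $g_kc(0,1)$. Thus $C_k=g_kC_0$.

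## 5. Proof of Theorem C

We prove the following stronger statement.

**Theorem 5.1.** *For every $p$, there are a sign $\varsigma$ and an equivalence $\Phi:\mathcal W(V_p)\to\mathrm{mf}(\mathbb A^{n+1},W_p)$ with $\Phi(C_k)\sim K(\varsigma k)$ for all $k\in\Lambda_p$.*

**Lemma 5.2.** *Theorem 5.1 holds if all $p_j\ge n+2$.*

*Proof.* Write $c=c(0,1)$. As $\delta\to0$, the curve $\gamma_j$ converges to the union of the rays of arguments $0$ and $2\pi/p_j$. So the sphere defining $S_0$ converges to
$$\Sigma=V_p\cap\bigcup_{l\in\{0,1\}^n}g_l\,\mathbb R^n_{\ge0}.$$
The convergence holds in the Hausdorff sense, and smoothly away from the coordinate hyperplanes.

We have $\phi\le\phi(c)$ on $\Sigma$, and $\phi>\phi(c)$ on $C_l\setminus\{g_lc\}$. So $C_l$ misses $\Sigma$ unless $l\in\{0,1\}^n$. In that case they meet only at $g_lc$, transversely.

For small $\delta$, the same counts hold for the sphere and the continued discs in the perturbed fibre. Since the sphere is compact, wrapped Floer cohomology with it is ordinary Floer cohomology. Translating by $g_k$ gives
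$$\dim HW^*(C_l,S_k)=\begin{cases}1&k\in l-\{0,1\}^n,\\0&\text{otherwise.}\end{cases}$$

Take $\Phi$ from (F6) and apply Lemma 3.1. If $\varsigma=1$, then $\Phi(C_l)\sim K(l)$. If $\varsigma=-1$, then $\Phi(C_l)\sim K((1,\dots,1)-l)$, and we compose $\Phi$ with the twist by $-\vec z_1-\dots-\vec z_n$. ∎

**Proposition 5.3.** *Let $q=(p_1,\dots,p_{n-1},2p_n)$. There is an equivalence*
$$\mathcal W(V_q)/\langle C_l:l_n\text{ odd}\rangle\simeq\mathcal W(V_p)$$
*taking $C_{(k_1,\dots,k_{n-1},2k_n)}$ to a shift of $C_k$ for every $k\in\Lambda_p$.*

*Proof.* Write $y=x_n^{p_n}$. For $0\le s\le1$, put
$$F_s=\sum_{j<n}y_j+sy^2+(1-s)y,\qquad Z_s=F_s^{-1}(1).$$
The critical values of $F_s$ are real and nonpositive, so $Z_s$ is smooth. We have $Z_0=V_p$ and $Z_1=V_q$. By Lemma 4.1(b), each $Z_s$ has a positive critical point $c_s$, which varies smoothly with $s$.

*Step 1: all the critical points.* Equation (4) reads
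$$\mu_j=\lambda p_jy_j\quad(j<n),\qquad\mu_n=\lambda p_n\big(2sy^2+(1-s)y\big).$$
Summing gives $\sum\mu_j/p_j=\lambda(1+sy^2)$.

If $x_n\ne0$, these equations give $\sum_{j<n}y_j=b\,(2sy^2+(1-s)y)$ for a real number $b\ge0$. Then $F_s=1$ becomes
$$(2b+1)s\,y^2+(b+1)(1-s)\,y=1,$$
which has only real solutions. So $y$ is real at every critical point. It follows that $0<\lambda<n/2$ and that $y_j\ge0$ for $j<n$. There are three cases.

- Some coordinate vanishes. The point is subcritical by Lemma 4.1(c).
- No coordinate vanishes and $y>0$. By Lemma 4.1(a), the point is $g_kc_s$ for some $k\in\Lambda_p$. Call it *inner*.
- No coordinate vanishes and $y<0$. Call the point *outer*.

If $x$ is outer, then $|x|$ is a critical point, with positive multiplier, on the fibre over $1$ of
$$F_s^-=\sum_{j<n}y_j+sy^2-(1-s)y.$$
This function is also convex in $(y_1,\dots,y_{n-1},y)$. So $|x|$ is the unique maximum point of $\phi$ on $\mathbb R^n_{\geq0}\cap\{F_s^-\le1\}$. For $s<1$ we have $F_s^-(c_s)<1$. Hence every outer point lies strictly above the level of $c_s$.

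*Step 2: the inner domain.* The function $e^\phi$ is a real polynomial, so $\phi|_{Z_s}$ has finitely many critical values. For $s<1$, let $N_s$ be a sublevel set of $\phi|_{Z_s}$ just above $\phi(c_s)$. Let $C_k(s)\subset N_s$ be the cocore of $g_kc_s$.

We claim that $\mathcal W(N_s)$, with its labelled objects $C_k(s)$, is independent of $s\in[0,1)$ up to equivalence. Fix $s_0$, and write $N_{s_0}=Z_{s_0}\cap\{\phi\le r_0\}$. For $s$ near $s_0$, the domains $Z_s\cap\{\phi\le r_0\}$ form a Liouville homotopy in which the inner cocores persist. All their other critical points are subcritical, since that condition is open. By (F2), restriction from this domain to $N_s$ is an equivalence preserving the inner cocores. Together with (F1), this proves local constancy, and hence the claim.

At $s=0$ we obtain $\mathcal W(V_p)$ with the objects $C_k$.

*Step 3: near $s=1$.* Truncate at a level above all the critical values of $\phi|_{V_q}$. For $s<1$ close to $1$, the truncated $Z_s$ is a small deformation of $V_q$, and all the discs $C_l$, $l\in\Lambda_q$, persist. The centre of $C_l$ becomes inner if $l_n$ is even, and outer if $l_n$ is odd. All other critical points are subcritical.

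So the cocores of the cobordism $Z_s\setminus N_s$ are the $C_l$ with $l_n$ odd. By (F2), $\mathcal W(N_s)$ is the stated quotient, and $C_{(k_1,\dots,k_{n-1},2k_n)}$ maps to $C_k(s)$. Step 2 completes the proof. ∎

*Proof of Theorem 5.1.* Suppose the theorem holds for $q=(p_1,\dots,p_{n-1},2p_n)$. The set $\{l:l_n\text{ odd}\}$ is invariant under $l\mapsto-l$. Taking quotients, Proposition 5.3 and Corollary 3.3 give the theorem for $p$, with the same sign.

By symmetry, we may halve any one exponent in this way. Given $p$, choose $N$ with all $2^Np_j\ge n+2$. Apply Lemma 5.2 to $2^Np$, and halve each exponent $N$ times. ∎

## 6. The cocores between $M_f$ and $V_p$

In this section $f=f_1=w_p-x^m$.

**Proposition 6.1.** *There is a band $B$ such that*
$$\mathcal W(M_f)\simeq\mathcal W(V_p)/\langle C_k:k\in B\rangle .$$

Choose $\epsilon_0>0$ small. For $|\epsilon|\le\epsilon_0$, let $D(\epsilon)\subset X_{1,\epsilon}$ be the cocore of the critical point that continues $c(1,0)$. By Lemma 4.2(d), for $|\epsilon|=\epsilon_0$ the cocores of the cobordism $X_{1,\epsilon}\setminus M_f$ are exactly
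$$h\,D(\chi(h)^{-1}\epsilon),\qquad h\in G.\tag{6}$$
We must continue these discs to $V_p$, past the circle of critical values of $f$.

**Lemma 6.2.** *Let $\zeta\in\chi(G)$ with $\zeta\ne1$. Consider the loop that runs radially from $-\zeta\epsilon_0$ towards $\zeta e_*$, encircles that critical value, and returns. For small $\epsilon_0$, its monodromy fixes $D(-\zeta\epsilon_0)$ up to shift.*

*Proof.* Let $\Sigma_\zeta=\bigcup_{\chi(h)=\zeta}h\,\Omega_{1,0}$, a compact set, and write $c=c(1,0)$. We have $\phi\le\phi(c)$ on $\Sigma_\zeta$, and $\phi>\phi(c)$ on $D(0)\setminus\{c\}$. Also $c\notin\Sigma_\zeta$, since $c$ has positive coordinates and $\zeta\ne1$. So $D(0)$ misses $\Sigma_\zeta$. For small $\epsilon_0$, so does $D(-\zeta\epsilon_0)$.

*The vanishing set.* Use symplectic parallel transport along the radial segment. We claim that every trajectory converging to a critical point over $\zeta e_*$ lies in $\Sigma_\zeta$.

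By the $G$-symmetry, it suffices to treat the segment $[e_*,-\epsilon_0]$ and the limit point $x_*$, and to show that the trajectory lies in $\Sigma_1$. The trajectory is a reparametrised flow line of $-\nabla\operatorname{Re}f$. Write
$$f=f_I(x_I)+\sum_{j\notin I}x_j^{p_j}.$$
The Kähler metric is a product, so the flow is a product. In each factor, the imaginary part of the corresponding summand is constant and its real part is nonincreasing. Convergence to $x_*$ therefore forces $x_j^{p_j}\ge0$ for $j\notin I$. Hence $f_I<0$ along the trajectory.

On $\mathbb R^I_{>0}$, the function $f_I$ has positive definite Hessian in the variables $y_j$. So $(x_*)_I$ is a nondegenerate minimum on the real locus, which is invariant under the flow. Its stable manifold in $\mathbb C^I$ has real dimension $|I|$, and therefore lies in $\mathbb R^I$. Since $f_I\ge0$ on the boundary of $\mathbb R^I_{\ge0}$, our trajectory has $x_I\in\mathbb R^I_{>0}$ throughout. Thus $x=h|x|$ with $h\in G$, $\chi(h)=1$, and $f(|x|)<0$. This proves the claim.

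*Transport across the singular fibre.* We make the usual correction of the connection at infinity. On the cylindrical ends of the completed fibres, Gray's theorem gives a connection preserving the Liouville forms. On a collar of $\{\phi=R\}$, it differs from the symplectic connection by fibrewise Hamiltonian vector fields. Cutting off the Hamiltonians joins the two connections. The resulting transport is exact and preserves cylindrical Lagrangians. The connection is unchanged near $\{x:|x|\in\Omega_{1,1}\}$, which contains $\Sigma_\zeta$ and all critical points of $f$.

A trajectory over the closed radial segment can now fail to extend only by converging to a critical point. By the claim, it then lies in $\Sigma_\zeta$. So $D(-\zeta\epsilon_0)$ can be transported all the way into the smooth locus of the singular fibre. From there it can be transported radially to all nearby fibres.

This gives a family of Lagrangian discs over the union of the segment and a small disc about $\zeta e_*$. The loop lies in this union, so (F1) proves the lemma. ∎

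*Proof of Proposition 6.1.* Let $\mathcal R$ be the slit annulus
$$\{\epsilon_0\le|\epsilon|\le1,\ |\arg\epsilon|<\pi\}$$
with the critical values of $f$ removed. The value $e_*$ lies on the slit. So $\pi_1(\mathcal R)$ is generated by the loops of Lemma 6.2, joined to $\epsilon_0$ along the inner arc.

Continuing $D(\epsilon_0)$ within $\mathcal R$ therefore defines an object $\mathcal D(\epsilon)\in\mathcal W(X_{1,\epsilon})$, up to shift, independently of the path. On the inner arc, $\mathcal D(\epsilon)\sim D(\epsilon)$.

The cocores of $c(1,e)$, $0\le e\le1$, persist for complex parameters near that interval. So we can follow them along a path in $\mathcal R$ from $\epsilon_0$ to $1$, with a small detour if the interval contains a nonzero critical value. Thus $\mathcal D(1)$ is the cocore of $c(1,1)$. By Lemma 4.2(b), decreasing $t$ from $1$ to $0$ takes it to $C_0$.

Put $\rho_\vartheta=\mathrm{diag}(e^{i\vartheta/p_j})$, which maps $V_p$ to $X_{0,e^{i\vartheta}}$. All fibres over the rectangle
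$$\{(t,e^{i\vartheta}):0\le t\le1,\ |\vartheta|<\pi\}$$
are smooth. Since the rectangle is simply connected, decreasing $t$ to $0$ takes
$$\mathcal D(e^{i\vartheta})\ \text{ to }\ \rho_\vartheta C_0\qquad(|\vartheta|<\pi).\tag{7}$$

Fix a generic angle $\vartheta_0$, and put $\epsilon=\epsilon_0e^{i\vartheta_0}$. Identify $\mathcal W(X_{1,\epsilon})$ with $\mathcal W(V_p)$ as follows: move $\epsilon$ radially to the unit circle, decrease $t$ to $0$, and apply $\rho_{-\vartheta_0}$.

For $h\in G$, write $\chi(h)=e^{ib}$ with $|b-\vartheta_0|<\pi$, and put $\vartheta=\vartheta_0-b$. The map $h$ carries the family over the path at angle $\vartheta$ isomorphically to the family over the path at angle $\vartheta_0$. By (7), our identification therefore takes the cocore $hD(\epsilon_0e^{i\vartheta})$ of (6) to
$$\rho_{-\vartheta_0}\,h\,\rho_\vartheta\,C_0=h\rho_{-b}\,C_0 .$$
Since $h_j^{p_j}=e^{ib}$, we have $h\rho_{-b}=g_k$ for some $k\in\Lambda_p$. So the cocore becomes $C_k$.

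It remains to determine which $k$ occur. We have $g_k\rho_b\in G$ exactly when $(g_k\rho_b)^m=e^{ib}$, that is, when
$$\nu(k)\equiv(1-\sigma)\frac b{2\pi}\pmod 1 .$$
As $b$ ranges over $(\vartheta_0-\pi,\vartheta_0+\pi)$, the right side sweeps out an open arc of length $1-\sigma$. For generic $\vartheta_0$, its endpoints are not values of $\nu$. So the $k$ that occur form a band, and (F2) completes the proof. ∎

## 7. Proofs of Theorems A and B

*Proof of Theorem B.* Since $\sigma\ne1$, a weighted rescaling of the variables and of $f$ reduces to $a=-1$. Proposition 6.1, Theorem 5.1 and Proposition 3.2 give, in turn,
$$\mathcal W(M_f)\simeq\frac{\mathcal W(V_p)}{\langle C_k:k\in B\rangle}\simeq\frac{\mathrm{mf}(\mathbb A^{n+1},W_p)}{\langle K(k):k\in\varsigma B\rangle}\simeq\mathrm{mf}(Y_m,W_{p,m}).$$
The last step uses that $\varsigma B$ is a band. ∎

*Proof of Theorem A.* Take $m=(1,\dots,1)$. The definitions of $W_{p,m}$, $L_{p,m}$ and $Y_m$ also make sense when $\sigma=1$. We have $W_{p,m}=vW_p$ and
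$$Y_m=\mathbb A^1_{z_0}\times(\mathbb A^n\setminus0)\times\mathbb A^1_v.$$
Also $L_{p,m}=L_p\oplus\mathbb Z\vec w$, where the first summand is generated by $\vec z_1,\dots,\vec z_n$. So (F4) gives
$$\mathrm{mf}(Y_m,W_{p,m})\simeq D^b\mathrm{Coh}(U_p).\tag{8}$$
If $\sum1/p_j<1$, the result follows from Theorem B.

Suppose $\sum1/p_j=1$. Then $f$ is weighted homogeneous. The equations $p_jy_j=-ax_1\cdots x_n$ show that its singularity is isolated except for finitely many nonzero $a$. The weighted Euler vector field is tangent to $f^{-1}(0)$ and transverse to all spheres about the origin. So one Milnor ball works for all admissible $a$. Moving $a$ to $0$ shows that $M_f$ is Liouville homotopic to $V_p$. Theorem C gives $\mathcal W(M_f)\simeq\mathrm{mf}(\mathbb A^{n+1},W_p)$.

Now use the weights $\omega$ from the proof of Proposition 3.2. This time $\omega(\vec z_0)=0$, so $Y_+=Y_m$. Thus (F3) gives $\mathrm{mf}(\mathbb A^{n+1},W_p)\simeq\mathrm{mf}(Y_m,W_{p,m})$, and (8) finishes the proof. ∎

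**Comparison with (1).** Let $n=3$. The map $z\mapsto[z_1^{p_1}:z_2^{p_2}:z_3^{p_3}]$ identifies $\{z_1z_2z_3\neq0\}\subset U_p$ with the torus in $\mathbb P^2$.

Near $z_1=0$, normalise $z_3=1$ and put $\xi=z_0z_2$. Then $U_p$ is locally an open substack of $[\mathbb A^2_{z_1,\xi}/(\mathbb Z/p_1)]$, with weights $(1,-1)$. The functions $s=z_1^{p_1}$ and $t=z_1^{p_1}+z_2^{p_2}+1=z_1\xi$ are coordinates on $\mathbb P^2$. The coarse space is given by $s\cdot\xi^{p_1}=t^{p_1}$.

Its minimal resolution is obtained by blowing up $s=t=0$ a total of $p_1$ times along the strict transform of the line $s=0$, and then deleting that strict transform. The same holds at the other two lines, and the three centres are collinear. So the minimal resolution of the coarse space of $U_p$ is Keating's $Y_{p_1,p_2,p_3}\setminus D$. The derived McKay correspondence [KV, CT] turns Theorem A into (1).
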